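# Convex spherical cubes and the sharp constant for cubical foams

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n$ we construct a convex polytope that tiles $\mathbb R^n$ by integer translations and has surface area $O(\sqrt n)$, within a constant factor of the ball of equal volume. This answers a question of Braverman and Minzer and of Naor and Regev. We also solve the cubical foam problem asymptotically: without convexity, the least surface area of an integer tile is $(2\sqrt2\,\pi+o(1))\sqrt n$.

## 1. Introduction

Lángi [L] proved that the regular truncated octahedron minimizes mean width among three-dimensional parallelohedra of unit volume. His motivation was Kelvin's problem: how small can the surface area of a space-filling cell be? The two surface-area conjectures stated in [L] have since been proved [HS, CN1, CN2], and the four-dimensional problem has been solved [NS1]. In high dimensions, Novaga and Song [NS2] showed that the least surface area of a unit-volume parallelohedron is $(2\sqrt{\pi e}+o(1))\sqrt n$. For the ball, the value is $(\sqrt{2\pi e}+o(1))\sqrt n$.

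In these results the lattice is free to vary. We consider the problem for the prescribed lattice $\mathbb Z^n$, which Feige, Kindler and O'Donnell [FKO] connected with parallel repetition.

An *integer tile* is a measurable set whose $\mathbb Z^n$-translates partition $\mathbb R^n$ up to null sets. It has volume one. We write $\operatorname{per}$ for perimeter in the sense of De Giorgi [M], which is ordinary surface area for convex bodies. The cube has perimeter $2n$.

### Previous results

*Arbitrary integer tiles.* Kindler, O'Donnell, Rao and Wigderson [KORW] constructed nonconvex "spherical cubes" of perimeter $O(\sqrt n)$. Their construction and that of Alon and Klartag [AK] give the bound $4\pi\sqrt n$. The isoperimetric inequality gives the lower bound $(\sqrt{2\pi e}-o(1))\sqrt n$.

*Convex integer tiles.* Whether a convex integer tile can have surface area $O(\sqrt n)$ was asked in [BM, Section 6] and [NR, Question 2]. Naor and Regev [NR] obtained $\sqrt n\,e^{O(\sqrt{\log n})}$. The best previous upper bound is $O(\sqrt{n\log n})$, due to Novaga and Song [NS2], whose theorem quoted above also gives the best previous lower bound.

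### New results

Throughout, $C$ denotes an absolute constant whose value may change.

**Theorem 1.** *For every $n$ there is a centrally symmetric convex polytope $K\subset\mathbb R^n$ that is an integer tile and satisfies*
$$\operatorname{per}(K)\le C\sqrt n .$$
*The same polytope has mean width at most $C\sqrt n$.*

Both estimates have the optimal order among all convex bodies of volume one, by the isoperimetric and Urysohn inequalities.

**Theorem 2.** *Let $A_n$ be the infimum of the perimeters of all integer tiles in $\mathbb R^n$. Then*
$$2\sqrt2\,\pi\sqrt n-Cn^{3/10}\ \le\ A_n\ \le\ 2\sqrt2\,\pi\sqrt n .$$

The constant $2\sqrt2\,\pi=8.885\ldots$ improves the upper bound $4\pi=12.566\ldots$. It also improves the lower bound $2\sqrt{\pi e}=5.844\ldots$ for convex integer tiles. In Section 5 we deduce that, compared with arbitrary foams, prescribing the cubic lattice costs asymptotically the factor $\sqrt{2\pi/e}$.

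### Methods and credit

The tile in Theorem 1 is the Voronoi cell of $\mathbb Z^n$ for a sparse quadratic form of bounded operator norm. Such a lattice has many short vectors, and their facets could contribute area of order $n$. We keep the short vectors but arrange that those defining facets are detected by summands of the form that have low rank. A trace identity then makes the total area of these facets small. Sparse parity-check matrices were introduced into this problem in [NR]. Our triangular arrangement of them resembles Spielman's codes [S]. The proof is elementary and self-contained.

The upper bound in Theorem 2 uses the density from [KORW], sampled by exponential clocks (compare [BNS]). The lower bound starts from the Gaussian multi-bubble theorem of Milman and Neeman [MN], applied to tilings as in [NS2]. The new steps convert that inequality into a Dirichlet eigenvalue bound and establish the sharp eigenvalue bound for sets that cover the torus $e^{o(n)}$ times.

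## 2. Proof of Theorem 1

We write $|x|$ for the Euclidean norm, $|x|_1$ for the $\ell_1$ norm, and $|x|_0$ for the number of nonzero coordinates. For a symmetric matrix $Q$, put $Q[x]=\langle Qx,x\rangle$.

### 2.1. A trace identity

For positive definite $Q$, the Voronoi cell
$$K_Q=\{x\in\mathbb R^n:\ Q[x]\le Q[x-z]\ \text{ for all }z\in\mathbb Z^n\}$$
is a centrally symmetric convex polytope and an integer tile. Its facets are the sets $F_z=K_Q\cap(K_Q+z)$, where $z$ ranges over a finite set $\mathcal F\subset\mathbb Z^n\setminus\{0\}$. The outer unit normal of $F_z$ is $Qz/|Qz|$. Define
$$\rho_z=\frac{\operatorname{vol}_{n-1}(F_z)}{2|Qz|}.$$
Since $|Qz|^2\le\|Q\|\,Q[z]$, we have
$$\operatorname{per}(K_Q)\le 2\|Q\|^{1/2}\sum_{z\in\mathcal F}\rho_z\sqrt{Q[z]}.\tag{1}$$

**Lemma 3.**

(a) *If $z\in\mathcal F$ and $y\in\mathbb Z^n$, then $|\langle Qz,y\rangle|\le Q[y]$.*

(b) *If $0\preceq P\preceq Q$, then $\sum_{z\in\mathcal F}\rho_zP[z]\le\operatorname{rank}P$.*

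*Proof.* The map $x\mapsto z-x$ preserves $F_z$, so the centroid of $F_z$ is $z/2$. In particular $z/2\in K_Q$. The inequalities $Q[z/2]\le Q[z/2\pm y]$ give (a).

Let $\nu$ be the outer unit normal. By the divergence theorem,
$$I=\int_{\partial K_Q}x\,\nu^{T}
=\sum_{z\in\mathcal F}\operatorname{vol}_{n-1}(F_z)\,\frac z2\,\frac{(Qz)^T}{|Qz|}
=\Big(\sum_{z\in\mathcal F}\rho_z\,zz^T\Big)Q .$$
Hence $\sum_z\rho_zP[z]=\operatorname{tr}(Q^{-1/2}PQ^{-1/2})$. The last matrix has the same rank as $P$, and its eigenvalues lie in $[0,1]$. This proves (b). ∎

### 2.2. Expanders

Fix the constants
$$R=2^{21},\qquad \alpha=\frac1{20000R}.$$
The next lemma is the standard unique-neighbour property of random graphs; see [SS]. It matters that the column sum does not depend on $R$.

**Lemma 4.** *For every $m\ge1$ there is an $m\times Rm$ matrix $H$ of nonnegative integers, with column sums $6$ and row sums $6R$, such that*
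$$|Hy|_0\ge2|y|_0\qquad\text{whenever }|y|_0\le\alpha m .$$

*Proof.* Take $Rm$ left vertices with $6$ half-edges each, and $m$ right vertices with $6R$ half-edges each. Match the left and right half-edges uniformly at random. Let $H$ record the edge multiplicities.

Fix a set $S$ of $s\le\alpha m$ left vertices and expose its $6s$ edges one at a time. Each lands on a previously hit vertex with conditional probability at most $6s/m$. If $S$ has fewer than $4s$ neighbours, this happens at least $2s$ times. So the probability that some set of size $s$ has fewer than $4s$ neighbours is at most
$$\binom{Rm}{s}2^{6s}\Big(\frac{6s}m\Big)^{2s}\le\Big(\frac{2304\,eRs}{m}\Big)^s\le3^{-s}.$$
Since $\sum_{s\ge1}3^{-s}<1$, there is a matching for which every such $S$ has at least $4|S|$ neighbours.

Only $6|S|$ edges leave $S$, so at least $2|S|$ of these neighbours receive exactly one edge from $S$. When $S$ is the support of $y$, the corresponding coordinates of $Hy$ are nonzero. ∎

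The row and column sums also give $\|H\|\le6\sqrt R$, $|Hy|_1\le6|y|_1$ and $|Hy|_0\le6|y|_0$.

### 2.3. The quadratic form

Suppose first that $n=1+R+\dots+R^k$. Put $n_i=R^{k-i}$ and write
$$x=(x_0,\dots,x_k),\qquad x_i\in\mathbb R^{n_i}.$$
For $1\le i\le k$, let $H_i:\mathbb R^{n_{i-1}}\to\mathbb R^{n_i}$ be given by Lemma 4. Define $U$ by
$$(Ux)_0=x_0,\qquad (Ux)_i=x_i-2H_ix_{i-1}\quad(1\le i\le k).$$
This is a triangular integer matrix with unit diagonal, so $U\mathbb Z^n=\mathbb Z^n$. Our form is
$$Q[x]=|Ux|^2+\sum_{i=0}^k\delta_i|x_i|^2,\qquad \delta_i=256^{-(i+1)}.\tag{2}$$
Its norm is bounded independently of $n$:
$$\|Q\|\le(1+12\sqrt R)^2+1.\tag{3}$$

Let $e$ be a standard basis vector of $\mathbb R^n$ and put $y=U^{-1}e$. The recursion defining $U$ gives $|y_i|_1\le12^i$. Therefore
$$Q[U^{-1}e]\le1+\sum_{i\ge0}\frac{144^i}{256^{i+1}}=1+\eta,\qquad \eta=\frac1{112}.\tag{4}$$

### 2.4. Facets of short vectors

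We first show that, after applying $U$, most nonzero coordinates of a facet vector are $\pm1$.

**Lemma 5.** *Let $z\in\mathcal F$, $v=Uz$ and $s=|v|_0$. Let $b$ be the number of coordinates of $v$ of absolute value at least $2$. Then*
$$s\le Q[z]\le2s,\qquad b\le s/4 .$$

*Proof.* Sum over the standard basis vectors $e$. By Lemma 3(a) and (4),
$$s\le|v|^2\le Q[z]=\sum_e\langle v,e\rangle\,\langle Qz,U^{-1}e\rangle\le(1+\eta)|v|_1 .$$
Every nonzero integer $t$ satisfies $t^2-|t|\ge2(|t|-1)$. Thus
$$2b\le2(|v|_1-s)\le|v|^2-|v|_1\le\eta|v|_1 .$$
It follows that $|v|_1\le s/(1-\eta/2)\le 3s/2$, which gives both upper bounds. ∎

The factor $2$ in the definition of $U$ prevents the entries $\pm1$ from cancelling as they pass through the expanders. This yields the main estimate. Put
$$\tau_\ell=\alpha n_\ell6^{-\ell}=\alpha n_0(6R)^{-\ell}\qquad(0\le\ell\le k).$$

**Lemma 6.** *For $0\le\ell\le k$,*
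$$\sum_{z\in\mathcal F,\ Q[z]\le\tau_\ell}\rho_zQ[z]\le\frac{16n_\ell}{\delta_\ell}.$$

*Proof.* Consider the form
$$P_\ell[x]=|x_\ell|^2+\sum_{i>\ell}|(Ux)_i|^2 .$$
Its rank is at most $\sum_{i\ge\ell}n_i\le2n_\ell$, and $\delta_\ell P_\ell\preceq Q$. By Lemma 3(b), it suffices to prove
$$P_\ell[z]\ge Q[z]/8\qquad\text{for }z\in\mathcal F\text{ with }Q[z]\le\tau_\ell.\tag{5}$$

Fix such a $z$, and let $v,s,b$ be as in Lemma 5. Let $s_i$ and $b_i$ be the contributions of block $i$ to $s$ and $b$, and put $t_i=|z_i|_0$. We have
$$z_0=v_0,\qquad z_i=v_i+2H_iz_{i-1}.$$
Thus $t_0=s_0$ and $t_i\le s_i+6t_{i-1}$, so $t_i\le6^is$. Since $s\le\tau_\ell$, we get $t_{i-1}\le\alpha n_\ell\le\alpha n_i$ for $1\le i\le\ell$. Lemma 4 therefore gives
$$|H_iz_{i-1}|_0\ge2t_{i-1}\qquad(1\le i\le\ell).$$

Take a coordinate in the union of the supports of $v_i$ and $H_iz_{i-1}$. If $v_i$ equals $\pm1$ there, then $z_i$ is odd there. If $v_i$ vanishes there, then $z_i$ is twice a nonzero integer there. Hence $z_i$ vanishes on at most $b_i$ coordinates of this union, and
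$$t_i\ge\max(s_i,2t_{i-1})-b_i\ge t_{i-1}+\frac{s_i}2-b_i .$$
Summing gives $t_\ell\ge\frac12\sum_{i\le\ell}s_i-b$. By integrality and Lemma 5,
$$P_\ell[z]\ge t_\ell+\sum_{i>\ell}s_i\ge\frac s2-b\ge\frac s4\ge\frac{Q[z]}8 .$$
This proves (5). ∎

### 2.5. Completion of the proof

Lemma 3(b) with $P=Q$, together with $n_0\ge n/2$, gives
$$\sum_{Q[z]>\tau_0}\rho_z\sqrt{Q[z]}\le\frac n{\sqrt{\tau_0}}\le\sqrt{2n/\alpha}.$$
For $0\le\ell<k$, Lemma 6 gives
$$\sum_{\tau_{\ell+1}<Q[z]\le\tau_\ell}\rho_z\sqrt{Q[z]}
\le\frac{16n_\ell}{\delta_\ell\sqrt{\tau_{\ell+1}}}
=16R\sqrt{\frac{n_0}\alpha}\,\Big(256\sqrt{6/R}\Big)^{\ell+1}.$$
These ranges include every facet vector, because $Q[z]\ge|Uz|^2\ge1>\tau_k$. Since $256\sqrt{6/R}=\sqrt3/4<1/2$, their total contribution is at most $C\sqrt n$. By (1) and (3),
$$\operatorname{per}(K_Q)\le C\sqrt n .$$

*General $n$.* Write $n$ greedily as a sum of numbers $N_k=1+R+\dots+R^k$. As $N_{k+1}=RN_k+1$, each is used at most $R$ times. Let $Q$ be the direct sum of the corresponding forms (2), and let $U$ be the corresponding block diagonal matrix. Then $K_Q$ is the product of the tiles already constructed. The factors have volume one, so their perimeters add:
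$$\operatorname{per}(K_Q)\le CR\sum_{N_k\le n}\sqrt{N_k}\le 2CR\sqrt n .$$

*Mean width.* Given $x\in K_Q$, round the coordinates of $Ux$ independently and without bias to adjacent integers, obtaining $v\in\mathbb Z^n$. Each rounding error has variance at most $1/4$. By (4),
$$Q[x]\le\mathbb E\,Q[x-U^{-1}v]\le\tfrac14\sum_eQ[U^{-1}e]\le n/2 .$$
The inverse of the form (2) has trace at most $\sum_in_i/\delta_i\le512n_0$. Adding over the factors gives $\operatorname{tr}Q^{-1}\le512n$.

The width of $K_Q$ in a unit direction $\theta$ is at most $2\sqrt{(n/2)\,Q^{-1}[\theta]}$. The spherical average of $Q^{-1}[\theta]$ is at most $512$, so the mean width is at most $32\sqrt n$. This proves Theorem 1. ∎

## 3. The upper bound in Theorem 2

On $\mathbb T=\mathbb R^n/\mathbb Z^n$ consider the smooth probability density
$$\psi(x)=\prod_{i=1}^n2\cos^2(\pi x_i).$$
If $X$ has density $\psi$, direct integration gives
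$$\mathbb E\,\nabla\log\psi(X)=0,\qquad\mathbb E\,|\nabla\log\psi(X)|^2=4\pi^2n.\tag{6}$$

Let $(y_j,t_j)_j$ be a Poisson process of unit intensity on $\mathbb T\times(0,\infty)$. Put
$$M(x)=\sup_j\frac{\psi(x-y_j)}{t_j},$$
and let $E_j$ be the set where $j$ is the unique maximizing index.

Almost surely the $y_j$ are dense, so compactness gives $\inf M>0$. Only finitely many $t_j$ lie below any given bound. Hence $M$ is the maximum of finitely many smooth functions, and only finitely many $E_j$ are nonempty.

For fixed $x$, the pairs $\big(x-y_j,\ t_j/\psi(x-y_j)\big)$ form a Poisson process with intensity $\psi(\xi)\,d\xi\,dt$. Consequently:

* the maximizing index $j$ is almost surely unique;
* $1/M(x)$ is exponential with mean one;
* $X'=x-y_j$ has density $\psi$ and is independent of $M(x)$.

In particular, almost surely the $E_j$ partition $\mathbb T$ up to a null set.

The function $\psi(\cdot-y_j)$ is bounded away from zero on $E_j$. So $E_j$ is relatively compact in the open unit cube centred at $y_j$, and it lifts to $\mathbb R^n$ with the same perimeter. The union $D$ of these lifts is a bounded integer tile with $\operatorname{per}(D)\le\sum_j\operatorname{per}(E_j)$.

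An additional point $(y,t)$ would receive the cell $\{x:\psi(x-y)/M(x)>t\}$. The Mecke formula [LP, Chapter 4] and the coarea formula therefore give
$$
\begin{aligned}
\mathbb E\sum_j\operatorname{per}(E_j)
&=\mathbb E\int_{\mathbb T}\int_0^\infty\operatorname{per}\Big\{x:\frac{\psi(x-y)}{M(x)}>t\Big\}\,dt\,dy\\
&=\mathbb E\int_{\mathbb T}\int_{\mathbb T}\frac{\psi(x-y)}{M(x)}\,\big|\nabla\log\psi(x-y)-\nabla\log M(x)\big|\,dy\,dx\\
&=\mathbb E\,\big|\nabla\log\psi(X)-\nabla\log\psi(X')\big| ,
\end{aligned}
$$
where $X,X'$ are independent with density $\psi$. By (6) and Cauchy–Schwarz, this is at most $\sqrt{8\pi^2n}$. Hence $A_n\le2\sqrt2\,\pi\sqrt n$. ∎

## 4. The lower bound in Theorem 2

In this section $\|\cdot\|$ is the $L^2$ norm and $|E|$ is the volume of a set $E$.

### 4.1. The Gaussian inequality

Let $\gamma$ be standard Gaussian measure, and let $\operatorname{per}_\gamma$ be perimeter weighted by its density. We use the following theorem.

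**Gaussian multi-bubble theorem** [MN]. *Let $2\le q\le d+1$. Among partitions of $\mathbb R^d$ into $q$ Borel sets of prescribed positive Gaussian measures, the sum of the Gaussian perimeters is minimized by the Voronoi cells of $q$ suitably placed equidistant points.*

The next consequence and its clock argument are from [NS2, Section 2.1]. We include the proof because we need it for arbitrary cells.

**Lemma 7.** *There is an absolute constant $C_0$ such that every countable measurable partition $(\Omega_i)$ of $\mathbb R^n$, with $p_i=\gamma(\Omega_i)>0$, satisfies*
$$\sum_i\operatorname{per}_\gamma(\Omega_i)\ge\sqrt2\sum_ip_i\Big(\sqrt{2\log(1/p_i)}-C_0\Big)_+ .$$

*Proof.* Merging cells does not increase the left side, and all terms on the right are nonnegative. It therefore suffices to treat finite partitions, with $q\ge2$ cells.

Taking a product with $\mathbb R^q$ preserves Gaussian measures and perimeters. By the multi-bubble theorem, the left side is at least $\sum_i\operatorname{per}_\gamma(S_i)$, where
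$$S_i=\{x\in\mathbb R^q:\ x_i+a_i\ge x_j+a_j\text{ for all }j\}$$
and the $a_i$ are chosen so that $\gamma(S_i)=p_i$.

The outer normals of $S_i$ are $(e_j-e_i)/\sqrt2$, so integration by parts gives $\operatorname{per}_\gamma(S_i)=\sqrt2\int_{S_i}x_i\,d\gamma$. If $\xi$ is a standard Gaussian vector and $I$ is the index of its cell, then
$$\sum_i\operatorname{per}_\gamma(S_i)=\sqrt2\,\mathbb E\xi_I .$$
Any random index $J$ with the same law as $I$ satisfies $\mathbb E\xi_J\le\mathbb E\xi_I$, because $\xi_J+a_J\le\xi_I+a_I$.

Let $\Phi$ be the normal distribution function, and let $J$ maximize $\Phi(\xi_i)^{1/p_i}$. Then
$$\mathbb P(J=i,\ \xi_i\le t)=\int_{-\infty}^t\Phi'(x)\Phi(x)^{(1-p_i)/p_i}\,dx=p_i\Phi(t)^{1/p_i}.$$
Thus $J$ has the required law, and $\mathbb E\xi_J=\sum_ip_i\mu(p_i)$, where
$$\mu(p)=\int_0^\infty\big(1-\Phi^{1/p}\big)-\int_{-\infty}^0\Phi^{1/p}\ \ge\ \mu(1)=0 .$$

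Put $w=\sqrt{2\log(1/p)}$. For $0\le t\le w-1$, the bound $1-\Phi(t)\ge\Phi'(t+1)$ gives
$$\Phi(t)^{1/p}\le\exp\Big(-(2\pi)^{-1/2}e^{(w-1-t)^2/2}\Big).$$
The integral of the right side over this range is bounded by an absolute constant. So is $\int_{-\infty}^0\Phi^{1/p}\le\int_{-\infty}^0\Phi$. Hence $\mu(p)\ge w-C_0$. ∎

Let $\gamma_\sigma$ be the density of $N(0,\sigma^2I)$. For a set $E$ with $0<|E|<\infty$, define
$$u_E=\mathbf 1_E*\gamma_\sigma,\qquad w_E=\sqrt{2\log(1/u_E)} .$$
Then $u_E$ is smooth, takes values in $(0,1)$, tends to zero at infinity, and has integral $|E|$.

Let $D$ be an integer tile of finite perimeter, with reduced boundary $\partial^*D$. Apply Lemma 7 to the cells $(D+z-y)/\sigma$, $z\in\mathbb Z^n$. Their Gaussian measures are $u_D(y-z)$, and their Gaussian perimeters are
$$\sigma\int_{\partial^*D}\gamma_\sigma(x+z-y)\,d\mathcal H^{n-1}(x).$$
Integrating over $y\in[0,1]^n$ gives
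$$\sigma\operatorname{per}(D)\ge\sqrt2\Big(\int_{\mathbb R^n}u_Dw_D-C_0\Big).\tag{7}$$

### 4.2. Reduction to a Dirichlet eigenvalue

The next lemma is a decay estimate in the style of Agmon.

**Lemma 8.** *Let $0<|E|<\infty$ and $\sigma,\lambda>0$. Suppose that $\|\nabla f\|\ge\lambda\|f\|$ for every nonnegative Lipschitz function $f$ vanishing outside $\{u_E>e^{-2\sigma^2\lambda^2}\}$. Then*
$$\int u_Ew_E\ge(2\sigma\lambda-4)|E| .$$

*Proof.* Write $u=u_E$ and $w=w_E$. We first check that $|\nabla w|\le1/\sigma$.

Fix $y$, let $g$ be a standard Gaussian vector, and let $G$ be the event $\{y+\sigma g\in E\}$. Then $\mathbb P(G)=u(y)$ and $\sigma\nabla u(y)=\mathbb E[g\mathbf 1_G]$. For a unit vector $\theta$ and $r>0$, Jensen's inequality gives
$$\exp\big(r\,\mathbb E[\langle g,\theta\rangle\mid G]\big)\le e^{r^2/2}/u(y).$$
Taking $r=w(y)$ yields $\sigma|\nabla u|\le uw$. Since $u=e^{-w^2/2}$, this says that $\sigma|\nabla w|\le1$.

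Put $a_0=2\sigma\lambda-2$, which we may assume is positive, and let $F(a)=\int_{\{w<a\}}u$. For $0<a\le a_0$, consider
$$f=\sqrt u\,\min\{1,(a-w)_+\}.$$
It vanishes outside $\{w<2\sigma\lambda\}=\{u>e^{-2\sigma^2\lambda^2}\}$. Almost everywhere,
$$\sigma|\nabla f|\le\frac a2f+\sqrt u\,\mathbf 1_{\{a-1<w<a\}} .$$
The hypothesis therefore gives
$$(\sigma\lambda-a/2)\|f\|\le\sqrt{F(a)-F(a-1)} .$$
Here $\sigma\lambda-a/2\ge1$ and $\|f\|^2\ge F(a-1)$. Thus $F(a-1)\le F(a)/2$, which also holds trivially for $a\le0$.

It follows that $F(a_0-j)\le2^{-j}|E|$ for all integers $j\ge0$. Hence
$$\int uw\ge\int_0^{a_0}\big(|E|-F(a)\big)\,da\ge(a_0-2)|E| .\qquad∎$$

### 4.3. Sets that cover the torus few times

The unit cube has first Dirichlet eigenvalue $\pi^2n$. We show that, to first order, no bounded set covering the torus at most $e^{o(n)}$ times has a smaller one. We begin in dimension one.

**Lemma 9.** *Let $g\ge0$ be a compactly supported Lipschitz function on $\mathbb R$. Let $\varepsilon>0$ and $L=1+\varepsilon$. Then*
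$$\|g\|\le\frac L\pi\|g'\|+\sqrt{L/\varepsilon}\,\big\|\min\{g,g(\cdot+1)\}\big\| .$$

*Proof.* Define
$$h(x)=\max_{I\ni x}\ \min_Ig,$$
where $I$ ranges over closed intervals of length $L$. Then $h$ is Lipschitz and $0\le h\le g$.

On any closed interval of length $L$, we have $h=g$ at a point where $g$ attains its minimum. So the components of the open set $\{g>h\}$ have length at most $L$.

We claim that $h$ is constant on each component. Around any point of $\{g>h\}$ there are an open interval $J$ and a number $c$ with $g>c>h$ on $J$. Take $y,y'\in J$, and let $I$ attain the maximum defining $h(y)$. Then $g\ge h(y)$ on the interval $I\cup J$, which contains a closed interval of length $L$ through $y'$. Thus $h(y')\ge h(y)$, and symmetry proves the claim.

Wirtinger's inequality on each component now gives
$$\|g-h\|\le(L/\pi)\|g'\| .$$

For $t>0$, the set $\{h>t\}$ is the union of those components $J$ of $\{g>t\}$ whose length exceeds $L$. Each of them satisfies
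$$|J\cap(J-1)|=|J|-1\ge(\varepsilon/L)|J| .$$
Hence $|\{h>t\}|\le(L/\varepsilon)\,|\{\min(g,g(\cdot+1))>t\}|$. Integrating against $2t\,dt$ bounds $\|h\|$ by the second term in the statement. Finally, $\|g\|\le\|g-h\|+\|h\|$. ∎

**Lemma 10.** *Let $f\ge0$ be a compactly supported Lipschitz function on $\mathbb R^n$, and let $N\ge1$. Suppose that every coset $x+\mathbb Z^n$ contains at most $N$ points where $f>0$. Then for $0<\varepsilon\le1$,*
$$\|\nabla f\|\ge\frac\pi{1+\varepsilon}\Big(\sqrt n-\sqrt{\varepsilon^{-1}\log_2N}\Big)\|f\| .$$

*Proof.* We use the standard fact that $m$ points of $\mathbb Z^n$ span at most $\frac m2\log_2m$ nearest-neighbour edges. To prove it, split the set by a coordinate hyperplane into nonempty parts of sizes $m_1\le m_2$. The crossing edges form a matching, so there are at most $m_1$ of them. Induction then applies, because
$$m_1\log_2m_1+m_2\log_2m_2+2m_1\le m\log_2m$$
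by concavity of the binary entropy.

Apply this fact to the sets $\{z\in\mathbb Z^n:f(x+z)^2>t\}$. Integrating over $t>0$ and $x\in[0,1]^n$ gives
$$\sum_{i=1}^n\big\|\min\{f,f(\cdot+e_i)\}\big\|^2\le\tfrac12(\log_2N)\|f\|^2 .$$

Now apply Lemma 9 on every line parallel to a coordinate axis. Take the $L^2$ norm over all these lines and all $n$ directions. Minkowski's inequality yields
$$\sqrt n\,\|f\|\le\frac{1+\varepsilon}\pi\|\nabla f\|+\sqrt{\frac{(1+\varepsilon)\log_2N}{2\varepsilon}}\,\|f\| .$$
Since $1+\varepsilon\le2$, the lemma follows. ∎

### 4.4. Completion of the proof

By enlarging $C$, we may assume that $n$ is large. Let $D$ be an integer tile of finite perimeter, and set
$$\sigma=n^{-3/10},\qquad\varepsilon=n^{-1/5},\qquad\lambda=\pi\sqrt n\,\frac{1-6\varepsilon}{1+\varepsilon}>0 .$$

Because $D$ tiles, $\sum_{z\in\mathbb Z^n}u_D(x+z)=1$ for every $x$. So $\{u_D>e^{-2\sigma^2\lambda^2}\}$ meets each coset of $\mathbb Z^n$ in at most $N=e^{2\sigma^2\lambda^2}$ points. Moreover,
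$$\log_2N\le\frac{2\pi^2}{\log2}\,\sigma^2n\le36\,\varepsilon^3n .$$
Lemma 10 shows that the hypothesis of Lemma 8 holds with this $\lambda$. Combining Lemma 8 with (7), we obtain
$$\operatorname{per}(D)\ge2\sqrt2\,\lambda-\frac{\sqrt2\,(C_0+4)}\sigma\ge2\sqrt2\,\pi\sqrt n-Cn^{3/10}.$$
This proves Theorem 2. ∎

## 5. Comparison with arbitrary foams

Lemmas 7 and 8 also extend the leading term of the lower bound in [NS2] from parallelohedra to arbitrary partitions. Let $B_T$ be the centred open ball of radius $T$.

**Corollary 11.** *Every countable partition $(\Omega_i)$ of $\mathbb R^n$ into measurable sets of volume at most one satisfies*
$$\liminf_{T\to\infty}\frac{\sum_i\operatorname{per}(\Omega_i;B_T)}{|B_T|}\ge2\sqrt{\pi en}-Cn^{1/6}.$$

*Proof.* We may assume that $n$ is large and that the numerator is finite for every $T$. Let $E_1,E_2,\dots$ be the non-null sets among the $\Omega_i\cap B_T$, and let $E_0=\mathbb R^n\setminus B_T$. For almost every $T$,
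$$\sum_{i\ge0}\operatorname{per}(E_i)\le\sum_i\operatorname{per}(\Omega_i;B_T)+2\operatorname{per}(B_T).$$
Apply Lemma 7 to the cells $(E_i-y)/\sigma$, drop the term $i=0$ on the right, and integrate over $y\in\mathbb R^n$. This gives
$$\sigma\sum_{i\ge0}\operatorname{per}(E_i)\ge\sqrt2\sum_{i\ge1}\Big(\int u_{E_i}w_{E_i}-C_0|E_i|\Big).$$

The first Dirichlet eigenvalue of $B_1$ is at least $(n/2-1)^2$. By the Faber–Krahn inequality, a Lipschitz function vanishing outside a bounded open set of volume $V$ satisfies $\|\nabla f\|\ge\lambda_*V^{-1/n}\|f\|$, where
$$\lambda_*=(n/2-1)|B_1|^{1/n}=\sqrt{\pi en/2}+O(1).$$
For $i\ge1$ we have $|\{u_{E_i}>t\}|\le1/t$. So Lemma 8 applies to each $E_i$ with $\lambda=\lambda_*e^{-2\sigma^2\lambda_*^2/n}$. Taking $\sigma=n^{-1/6}$ gives
$$\sum_{i\ge0}\operatorname{per}(E_i)\ge\big(2\sqrt{\pi en}-Cn^{1/6}\big)|B_T| .$$
Divide by $|B_T|$ and let $T\to\infty$. The exceptional radii do not matter, since the numerator is monotone in $T$. ∎

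The lattice Voronoi cells of [NS2] attain this bound to first order. By Theorem 2, the best integer tile therefore has $\sqrt{2\pi/e}+o(1)\approx1.52$ times the surface area per cell of the best unrestricted foam.

We leave two questions open. The constant in Theorem 1 is very large, and we do not know whether convex integer tiles can attain $2\sqrt2\,\pi$. Also, by Cauchy's formula the hyperplane projections of our tile have bounded *average* volume. We do not know whether a convex integer tile can have *all* its hyperplane projections of bounded volume; [NS2] achieves $O(\sqrt{\log n})$.
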